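\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\bk}{\Bbbk}
\newcommand{\bbX}{\mathbb X}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathbf m}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\su}{\mathsf u}
\newcommand{\Uz}{(\mathcal U\mathfrak g)_0}
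\newcommand{\aff}{\mathrm{aff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}

\title[Koszulity and Lusztig's formula]{Koszulity of restricted enveloping algebras and Lusztig's character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fg$ be the Lie algebra of a simply-connected semi-simple group $G$ in characteristic $p>0$. We prove, with no assumption on $p$, that the restricted enveloping algebra of $\fg$ admits a Koszul grading if and only if Lusztig's character formula holds for all simple $G_1T$-modules. If $p$ is good, the same is true block by block. In particular, for $p$ larger than the Coxeter number Koszulity is equivalent to Lusztig's conjecture, and Soergel's conjecture that it always holds in this range is false. We also remove the two auxiliary hypotheses from Riche's description of the Koszul duals of the singular blocks.
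\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{}

Let $G$ be a simply-connected semi-simple group over an algebraically closed field $\bk$ of characteristic $p>0$, with Lie algebra $\fg$, maximal torus $T$ and Coxeter number $h$. Let $\Uz$ be the restricted enveloping algebra. Soergel \cite{So} conjectured that $\Uz$ admits a Koszul grading whenever $p>h$.

Assume that $p>h$ and that Lusztig's conjecture holds. Andersen, Jantzen and Soergel \cite{AJS} proved that the regular blocks are then Koszul. Riche \cite{R1} treated the singular blocks, and described the dual rings of all blocks. For singular blocks he needs two more hypotheses, on the sheaves $\cD^\lambda_\cP$ of twisted crystalline differential operators on partial flag varieties:
\begin{equation}\label{eq:hyp}
R^i\Gamma(\cD^\lambda_\cP)=0\ \text{ for } i>0,\qquad \cU\fg\to\Gamma(\cD^\lambda_\cP)\ \text{ is surjective.}
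\end{equation}
All these conditions hold for $p\gg0$, so that $\Uz$ is Koszul for $p\gg0$. The later papers \cite{R2,AK} work under the same conditions. On the other hand, Williamson \cite{Wi} has shown that Lusztig's conjecture fails for many primes $p>h$. This leaves the question of the primes for which $\Uz$ is Koszul.

\subsection{}

Lusztig's formula can be stated as a formula for the composition multiplicities of baby Verma modules for $G_1T$. In this form it makes sense for every block and every $p$, see Definition \ref{def:LF}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $p$ be any prime.
\begin{enumerate}
\item[(i)] If a block of $\Uz$ admits a Koszul grading, or only a quadratic grading, then Lusztig's formula holds for this block.
\item[(ii)] If $p$ is good for $G$, every block for which Lusztig's formula holds admits a Koszul grading.
\item[(iii)] The algebra $\Uz$ admits a Koszul grading if and only if Lusztig's formula holds for all its blocks.
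\end{enumerate}
\end{thm}

Part (ii) covers all primes in type $\mathbf A$, and all $p\geq7$ in any type. We do not know whether it holds for individual blocks in bad characteristic. For the whole algebra the bad primes are settled by Proposition \ref{prop:bad}: if $G$ is quasi-simple and $p$ is bad, then $\Uz$ is Koszul exactly when $G$ is of type $\mathbf G_2$ and $p=2$.

\begin{cor}\label{cor:main}
For $p>h$ the following are equivalent: $\Uz$ admits a Koszul grading; its principal block admits a quadratic grading; Lusztig's conjecture holds for restricted weights.
\end{cor}

By \cite{Wi}, it follows that $(\cU\mathfrak{sl}_n)_0$ fails to be Koszul for some primes which grow exponentially with $n$. So Soergel's conjecture is false, and remains false if $h$ is replaced by any polynomial in $h$. In the other direction, any bound for Lusztig's conjecture, such as that of \cite{Fi}, is a bound for the Koszulity of all blocks.

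\subsection{}

The description of the dual rings in \cite{R1} also holds for every $p>h$ for which $\Uz$ is Koszul.

\begin{thm}\label{thm:dual}
Assume that $p>h$ and that Lusztig's conjecture holds for restricted weights. Then \eqref{eq:hyp} holds for every partial flag variety $\cP=G/P$ and every character $\lambda$ of $P$ which is a regular weight. Hence \cite[Theorems 10.2.4 and 10.3.1]{R1} need no further assumption. In particular, the Koszul dual of a singular block governs the finitely generated modules with generalized trivial central character over the corresponding ring $\Gamma(\cD^\lambda_\cP)$.
\end{thm}

\subsection{}

For $p<h$ there are no regular weights, so we cannot obtain a block by translation from a regular one. Instead we consider gradings of a block which are compatible with the Weyl group and with duality, and which satisfy one normalization. We show that such a grading is positive if and only if Lusztig's formula holds (Theorem \ref{thm:positive}). The idea of determining multiplicities by $W$-symmetry, duality and a degree bound comes from Lusztig \cite{Lu}. Earlier homological criteria for Lusztig's conjecture, in regular blocks, are due to Andersen \cite{An} and to Cline, Parshall and Scott \cite{CPS}.

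Every quadratic grading is conjugate to a grading of this kind, which gives (i). For (ii) we construct such a grading from the localization theory of \cite{BMR2}, starting from the construction of \cite[\S6.3]{R1}. Then we show that it is Koszul as soon as it is positive (Proposition \ref{prop:criterion}). This step uses the linear Koszul duality of Mirkovi\'c and Riche, and Grothendieck duality on $T^*\cP$. It was suggested by an argument of Kaledin \cite[\S5.5]{BM}, which deduces Koszulity from positivity for the noncommutative Springer resolution.

\subsection{Organization of the paper}

Section \ref{sec:graded} introduces the gradings we use. In section \ref{sec:positivity} we relate their positivity to Lusztig's formula, and prove Theorem \ref{thm:main}(i). Section \ref{sec:geometric} contains the geometric arguments, and section \ref{sec:good} the proof of Theorem \ref{thm:main}(ii). Theorem \ref{thm:dual} is proved in section \ref{sec:dual}. Bad primes, and Theorem \ref{thm:main}(iii), are treated in section \ref{sec:bad}.

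\section{Graded $G_1T$-modules}\label{sec:graded}

In this section and the next, $p$ is arbitrary and $G$ is any connected reductive group with simply-connected derived subgroup.

\subsection{Notation}

Let $\bbX$, $R\supset R^+$ and $W$ be the weight lattice, the (positive) roots and the Weyl group. Let $w_0\in W$ be the longest element. Fix $\rho\in\bbX$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple roots $\alpha$. The group $W_\aff=W\ltimes\bbZ R$ acts on $\bbX\otimes\mathbb R$. It also acts on $\bbX$ by the dot-action, for which $\lambda\mapsto x_\lambda:=(\lambda+\rho)/p$ is equivariant.

We use the basic theory of finite dimensional $G_1T$-modules, as in \cite[II.9, II.11]{Ja}. Let $L(\lambda)$, $Z(\lambda)$ be the simple module and the baby Verma module of highest weight $\lambda$, and $Q(\lambda)$ their projective cover. Let $\tau$ be the Chevalley anti-involution, and $Z'(\lambda)$ the $\tau$-dual of $Z(\lambda)$. The group $\Ext^i_{G_1T}(Z(\lambda),Z'(\nu))$ is $\bk$ if $i=0$ and $\lambda=\nu$, and is zero otherwise.

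The blocks of $\Uz$ correspond to the sets $W\bullet\mu+p\bbX$ \cite[II.9.22]{Ja}. We fix $\mu$, denote its block by $\su$ and the radical of $\su$ by $J$, and put $\Omega=W_\aff\bullet\mu$. Every simple $\su$-module is the restriction of some $L(\lambda)$ with $\lambda\in\Omega$.

We identify $\bbZ$-gradings of $\su$ with cocharacters of $\Aut(\su)$, and we put $(V\langle j\rangle)_n=V_{n-j}$. A grading is \emph{positive} if $\su_{<0}=0$ and $\su_{>0}=J$. It is \emph{quadratic} if moreover $\su$ is generated over $\su_0$ by $\su_1$, with relations in degree $2$. A positive grading is Koszul if and only if $\Ext^i(L,L'\langle j\rangle)=0$ for $j\neq i$ and all simple graded modules $L,L'$ of degree $0$. Koszul gradings are quadratic, and for a quadratic grading this vanishing holds for $i\leq2$. See \cite[\S2]{BGS}.

\subsection{Lusztig's formula}\label{ss:LF}

Alcoves are taken with respect to the hyperplanes $\langle x,\beta^\vee\rangle\in\bbZ$, so they do not depend on $p$. Let $C(\lambda)$ be the alcove containing $x_\lambda-\varepsilon\rho$ for small $\varepsilon>0$, that is, the alcove with $x_\lambda$ in its upper closure.

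Let $G'$ be the group with the root datum of $G$ in a characteristic $\ell\gg0$. We label the weights in the orbit $W_\aff\bullet0$ of $G'$ by their alcoves, and put
\[
m_{C,C'}:=[Z(C):L(C')].
\]
Lusztig's conjecture holds for $G'$ (see \cite{AJS,Fi}). So these numbers do not depend on $\ell$; they are the values at $1$ of the periodic polynomials of \cite{Lu}. Moreover the principal block of $G'$ is Koszul \cite[18.21]{AJS}.

\begin{defin}\label{def:LF}
\emph{Lusztig's formula holds for} $\su$ if
\[
[Z(\lambda):L(\nu)]=m_{C(\lambda),C(\nu)}\qquad\text{for all }\lambda,\nu\in\Omega.
\]
\end{defin}

Both sides are invariant under translation by $p\bbX$, so the condition depends only on $\su$. It does not change on passing to the derived subgroup. If $p>h$, the formula for $\mu=0$ is a standard equivalent form of Lusztig's conjecture for restricted weights (see \cite{Ka}, \cite[\S1.1]{AK}). By the translation principle \cite[II.9.22]{Ja}, it then implies the formula for all blocks.

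\subsection{Reminder on baby Verma modules}\label{ss:verma}

Write $\lambda=\lambda^0+p\lambda^1$ with $\lambda^0$ restricted. The twist of $L(\lambda)$ by $w\in W$ is $L(w\star\lambda)$, where $w\star\lambda:=\lambda^0+pw\lambda^1$. The twist of $Z(\lambda)$ by $w_0$ is $Z'(\lambda^\dagger)$, where $\lambda^\dagger:=w_0\bullet\lambda+p\sum_{\beta>0}\beta$.

Fix a simple root $\alpha$, and write $\langle\lambda+\rho,\alpha^\vee\rangle=ap+r$ with $0<r\leq p$. Then $s_\alpha\star\lambda=\lambda-ap\alpha$. Let $G_\alpha$ be the Levi subgroup with roots $\pm\alpha$. Let $I(\lambda)$ be the quotient of $Z(\lambda)$ which is parabolically induced from the $r$-dimensional simple $(G_\alpha)_1T$-module of highest weight $\lambda$. Its twist by $s_\alpha$ is $I(s_\alpha\star\lambda)$.

If $r=p$ then $I(\lambda)=Z(\lambda)$. If $r<p$, put $\lambda_0=\lambda$, $\lambda_1=\lambda-r\alpha$ and $\lambda_{k+2}=\lambda_k-p\alpha$. Then there are exact sequences
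\begin{equation}\label{eq:ses}
0\to I(\lambda_{k+1})\to Z(\lambda_k)\to I(\lambda_k)\to0.
\end{equation}

For $\Gamma\subset\bbX$, let $Q(\lambda)^\Gamma$ be the largest quotient of $Q(\lambda)$ with weights in $\Gamma$. Both $Z(\lambda)$ and $I(\lambda)$ are of this form. For the first take $\Gamma=\{\nu\leq\lambda\}$, and for the second remove $\lambda-r\alpha$ from this set.

\subsection{Symmetric gradings}\label{ss:symmetric}

The group $G$ and the anti-involution $\tau$ act on $\su$. Let $\su^\nu$ ($\nu\in\bbX$) be the weight spaces.

\begin{defin}
A grading of $\su$ is \emph{symmetric} if it commutes with $T$, if $\su/J$ is in degree $0$, and if for each $\phi\in N_G(T)\cup\{\tau\}$ there is an automorphism $g$ of $\su$, commuting with $T$ and trivial on $\su/J$, such that $g\phi$ preserves degrees.
\end{defin}

\begin{lem}\label{lem:symmetric}
Let $H\subset\Aut(\su)$ be a closed connected solvable subgroup, trivial on $\su/J$ and normalized by $G$ and $\tau$. Let $H_{\rm u}$ be its unipotent radical. Any cocharacter $c$ of $H$ whose image $\bar c$ in $H/H_{\rm u}$ is fixed by $\tau$ is conjugate under $H$ to a symmetric grading.
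\end{lem}

\begin{proof}
The connected group $G$ acts trivially on the torus $H/H_{\rm u}$. So the centralizer $H^T$, which is connected, surjects onto $H/H_{\rm u}$, and contains a maximal torus of $H$. We may thus assume that $c$ has values in $H^T$. Each $\phi$ normalizes $H^T$ and fixes $\bar c$. The maximal tori of $H^T$ are conjugate and map isomorphically to $H/H_{\rm u}$. Hence some $g\in H^T$ conjugates $\phi c\phi^{-1}$ to $c$.
\end{proof}

Fix a symmetric grading, and place each $L(\lambda)$ in degree $0$. A \emph{graded $G_1T$-module} will mean a finite dimensional $\bbX\times\bbZ$-graded $\su$-module with composition factors among the $L(\lambda)\langle j\rangle$, $\lambda\in\Omega$. The Grothendieck group of such modules is
\[
K=\bigoplus_{\lambda\in\Omega}\bbZ[v^{\pm1}]\,l_\lambda,\qquad v^jl_\lambda=[L(\lambda)\langle j\rangle].
\]
We let $W$ act linearly on $K$ by $wl_\lambda=l_{w\star\lambda}$, and define an involution by $\overline{v^jl_\lambda}=v^{-j}l_\lambda$.

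A graded lift of an indecomposable module is unique up to shift \cite[Appendix E]{AJS}. We grade $Q(\lambda)$ so that its head is in degree $0$. The quotients $Q(\lambda)^\Gamma$ inherit a grading, which gives classes $z_\lambda=[Z(\lambda)]$ and $i_\lambda=[I(\lambda)]$ in $K$. They satisfy
\begin{equation}\label{eq:sym}
s_\alpha i_\lambda=i_{s_\alpha\star\lambda},\qquad w_0z_\lambda\in v^{\bbZ}\,\overline{z_{\lambda^\dagger}}.
\end{equation}
Indeed, let $\phi$ represent $w\in W$. Twisting by $g\phi$ is an autoequivalence of graded modules which induces $w$ on $K$ and on weights. So it takes $Q(\lambda)^\Gamma$ to $Q(w\star\lambda)^{w\Gamma}$, a graded lift of the usual twist. In the same way $g\tau$ gives a duality which induces the involution of $K$. It takes $Z(\lambda)$ to the largest submodule with weights $\leq\lambda$ of the injective hull of $L(\lambda)$, a graded lift of $Z'(\lambda)$. Now \eqref{eq:sym} follows from \S\ref{ss:verma}.

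\subsection{Admissible gradings}\label{ss:admissible}

Let $S={\rm S}(\fg^{(1)})$ be the Frobenius center of $\cU\fg$. Let $\alpha$ be a simple root, and $f$ a root vector for $-\alpha$. Map $S$ to the dual numbers $\bk[\epsilon]$ by sending $f^p$ to $\epsilon$ and the other weight spaces of $\fg^{(1)}$ to $0$. Let $\widetilde\su$ be the direct factor of $\cU\fg\otimes_S\bk[\epsilon]$ which lifts $\su$.

Given a $\su$-module $V$, lift a projective resolution of $V$ to a sequence of projective $\widetilde\su$-modules with maps $\widetilde d$, and write $\widetilde d^{\,2}=\epsilon\xi$. As in \cite{Ei}, this defines a class $\xi_V\in\Ext^2_\su(V,V)$, natural in $V$.

\begin{defin}
A symmetric grading is \emph{admissible} if $\xi_L$ belongs to $\Ext^2(L,L\langle2\rangle)$ for all simple modules $L$ and all simple roots $\alpha$.
\end{defin}

\begin{lem}\label{lem:quadratic}
If $\su$ has a quadratic grading, it has a positive admissible one.
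\end{lem}

\begin{proof}
Let $H$ be the identity component of the group of automorphisms which are trivial on $\su/J$ and scalar on $J/J^2$. This scalar is invariant under $\tau$, and has unipotent kernel. By Lemma \ref{lem:symmetric}, the grading is conjugate to a symmetric one. The latter is still quadratic, so its groups $\Ext^2$ between simple modules are of degree $2$.
\end{proof}

\begin{lem}\label{lem:degree}
For an admissible grading, $z_\lambda=i_\lambda+v\,i_{\lambda_1}$ whenever $r<p$.
\end{lem}

\begin{proof}
The kernel in \eqref{eq:ses} is $I(\lambda_{k+1})\langle n_k\rangle$ for some integer $n_k$. We show that $n_0+n_1=2$ and that $n_0=n_1$.

Grade the modules $Z'(\nu)$ with socle in degree $0$, and let $\theta$ be the composition $I(\lambda)\to L(\lambda)\to Z'(\lambda)$. Consider
\[
\theta\circ\xi_{I(\lambda)}\in\Ext^2_{G_1T}(I(\lambda),Z'(\lambda-p\alpha)).
\]
This class factors through $\xi_{L(\lambda)}$, so it has degree $2$. To see that it is non-zero, restrict to $\bk[f]/(f^p)$. This is compatible with $\xi$, since $\widetilde\su$ is free over $\bk[f]/(f^{2p})$. Then compose with the inclusion $\bk[f]/(f^r)\to I(\lambda)$ and with the projection of $Z'(\lambda)$ to its highest weight space. The minimal resolution of $\bk[f]/(f^r)$ has differentials $f^r,f^{p-r},\dots$, so we obtain a generator of $\Ext^2(\bk[f]/(f^r),\bk)=\bk$.

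On the other hand, $I(\lambda)$ has the graded resolution
\[
\cdots\to Z(\lambda-p\alpha)\langle n_0+n_1\rangle\to Z(\lambda_1)\langle n_0\rangle\to Z(\lambda).
\]
So the group $\Ext^2_{G_1T}$ above is concentrated in degree $n_0+n_1$, and $n_0+n_1=2$.

Next, let $\bar\su$ be the quotient of $\bigoplus_j\su^{j\alpha}$ by the ideal spanned by the products $\su^{j\alpha-\nu}\su^\nu$, where $\nu\in(\mathbb NR^++\bbZ\alpha)\smallsetminus\bbZ\alpha$. By the PBW theorem, $\bar\su$ is a direct factor of the restricted enveloping algebra of $G_\alpha$. It inherits both gradings and the anti-automorphism $g\tau$. Keeping only the weights in $\lambda+\bbZ\alpha$, the module $L(\lambda_k)$ gives a simple $\bar\su$-module $\bar L_k$, and $Z(\lambda_k)$ gives a non-split extension of $\bar L_k$ by $\bar L_{k+1}\langle n_k\rangle$. By duality, the one-dimensional spaces $\Ext^1(\bar L_k,\bar L_{k+1})$ and $\Ext^1(\bar L_{k+1},\bar L_k)$, taken over $(G_\alpha)_1T$, both have degree $n_k$. The projective cover of $\bar L_1$ has a simple socle, and radical layers $\bar L_1$, $\bar L_0\oplus\bar L_2$, $\bar L_1$. The degree of its socle is therefore both $2n_0$ and $2n_1$.
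\end{proof}

\section{Positivity and Lusztig's formula}\label{sec:positivity}

In this section we compare the classes $z_\lambda$ with classes obtained from $G'$.

\subsection{Standard families}

\begin{defin}
A family $(z_\lambda)_{\lambda\in\Omega}$ in $K$ is \emph{standard} if:
\begin{enumerate}
\item[(a)] $z_\lambda=l_\lambda+\sum_{\nu<\lambda}d_{\lambda\nu}l_\nu$ with $d_{\lambda\nu}\in\mathbb N[v^{\pm1}]$, and the differences $\lambda-\nu$ which occur are bounded;
\item[(b)] for each simple root $\alpha$ there are $i_\lambda\in K$, with non-negative coefficients, such that $s_\alpha i_\lambda=i_{s_\alpha\star\lambda}$, and $z_\lambda$ equals $i_\lambda$ if $r=p$ and $i_\lambda+v\,i_{\lambda_1}$ if $r<p$;
\item[(c)] $w_0z_\lambda\in v^\bbZ\,\overline{z_{\lambda^\dagger}}$.
\end{enumerate}
It is \emph{positive} if $d_{\lambda\nu}\in v\mathbb N[v]$ for all $\nu<\lambda$.
\end{defin}

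By \eqref{eq:sym} and Lemma \ref{lem:degree}, an admissible grading gives a standard family.

\begin{prop}\label{prop:unique}
Let $z$ and $z^\circ$ be standard families, with $z^\circ$ positive. The following are equivalent: $z$ is positive; $z=z^\circ$; $z$ and $z^\circ$ agree at $v=1$.
\end{prop}

\begin{proof}
Let $\wh K$ be the module of formal sums $\sum a_\nu l_\nu$, $a_\nu\in\bbZ[v^{\pm1}]$, with support bounded above. Let $d,d^\circ$ be the unitriangular matrices of the two families, and put $c=(d^\circ)^{-1}d$. The automorphism $\Psi:l_\lambda\mapsto\sum c_{\lambda\nu}l_\nu$ of $\wh K$ sends $z^\circ_\lambda$ to $z_\lambda$.

We claim that $\Psi(wz_\lambda^\circ)=wz_\lambda$ for all $w$ and $\lambda$. Assume this for $w$, and let $\alpha$ be simple with $w\alpha>0$. If $r=p$ then $wi_\lambda=wz_\lambda$. If $r<p$ then
\[
wi_\lambda=\sum_{k\geq0}(-v)^k\,wz_{\lambda_k}.
\]
This holds in $\wh K$ because $wz_{\lambda_k}$ and $wi_{\lambda_k}$ are supported at bounded distance from $w\lambda-\frac{kp}2w\alpha$. The same formulas hold for $z^\circ$, so $\Psi(wi^\circ_\lambda)=wi_\lambda$ for all $\lambda$. By (b), $ws_\alpha z_\lambda$ is $wi_{s_\alpha\star\lambda}$ or $wi_{s_\alpha\star\lambda}+v\,wi_{s_\alpha\star\lambda_1}$, and similarly for $z^\circ$. This proves the claim for $ws_\alpha$, hence for all $w$.

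For $w=w_0$, condition (c) gives $\Psi(\overline{z^\circ_\lambda})\in v^\bbZ\overline{z_\lambda}$. The coefficient of $l_\lambda$ shows that the power of $v$ is trivial. Thus $\overline{d^\circ}c=\overline d$, and $c=\overline c$.

Suppose that $z\neq z^\circ$. Choose $\nu<\lambda$ with $c_{\lambda\nu}\neq0$ and $\lambda-\nu$ of minimal height. Then
\[
d_{\lambda\nu}=d^\circ_{\lambda\nu}+c_{\lambda\nu}.
\]
For $n\leq0$, the coefficient of $v^n$ in $c_{\lambda\nu}$ is that of $d_{\lambda\nu}$, so it is non-negative. Since $c_{\lambda\nu}$ is non-zero and invariant under $v\mapsto v^{-1}$, all its coefficients are non-negative, and one with $n\leq0$ is positive. Hence $z$ is not positive, and $d_{\lambda\nu}(1)>d^\circ_{\lambda\nu}(1)$.
\end{proof}

\subsection{The generic family}\label{ss:generic}

The facet of $x_\mu$ may contain no weight of $G'$. We therefore translate to it only on the level of Grothendieck groups.

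For an alcove $C$, let $\lambda_C$ be the unique element of $\Omega$ with $x_{\lambda_C}\in\overline C$. Let $\Theta$ be the set of types of the walls of $C$ which contain this point; it does not depend on $C$. Write $Cs>C$ if $C$ is on the negative side of its wall of type $s$. The fibers of $C\mapsto\lambda_C$ are the orbits of the group generated by $\Theta$, acting on the right. Moreover $C=C(\lambda_C)$ if and only if $Cs>C$ for all $s\in\Theta$ \cite[II.6.11]{Ja}.

By Lemma \ref{lem:quadratic}, the principal block of $G'$ has a positive admissible grading. Let $K'$ be the corresponding Grothendieck group, with its positive standard family $(z_C)$. Define a linear map $\pi:K'\to K$ by $\pi(l_{C(\lambda)})=l_\lambda$ for $\lambda\in\Omega$, and $\pi(l_C)=0$ for the other alcoves. It commutes with the involutions, with translations by $\bbZ R$, and with $W$.

\begin{prop}\label{prop:generic}
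The elements $z_\lambda^\circ:=\pi(z_{C(\lambda)})$ form a positive standard family, and $\pi(z_C)\in v^\bbZ z^\circ_{\lambda_C}$ for every alcove $C$.
\end{prop}

\begin{proof}
For the second assertion it is enough to compare $C$ and $Cs$, where $s\in\Theta$ and $Cs>C$. Let $F$ and $F^*$ be the biadjoint translation functors of $G'$ onto and out of the $s$-wall \cite[II.9.22]{Ja}. The module $FZ(C)\cong FZ(Cs)$ is a baby Verma module, $FL(C')\neq0$ if and only if $C's>C'$, and there is an exact sequence
\[
0\to Z(Cs)\to F^*FZ(Cs)\to Z(C)\to0.
\]
The counit $F^*FZ(Cs)\to Z(Cs)$ is non-zero. It is not surjective, as $FL(Cs)=0$. Endomorphisms of baby Verma modules are scalar, so it factors through $Z(C)$. Hence there is a non-zero homogeneous morphism $\varphi:Z(C)\to Z(Cs)$. Its image has $L(C)$ as a quotient. So $F\varphi$ is non-zero, and is an isomorphism. The composition factors $L(C')$ of the kernel and cokernel of $\varphi$ thus satisfy $C's<C'$, and are killed by $\pi$. This proves the second assertion.

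Condition (c) follows from this assertion and from (c) for $G'$, since $\dagger$ is given by an element of $W_\aff$ which does not depend on the characteristic. If $m_{C,C'}\neq0$ then $\lambda_{C'}\leq\lambda_C$, by strong linkage \cite[II.9.15]{Ja}. This gives (a), and positivity is inherited from $(z_C)$.

For (b), put $i^\circ_\lambda=\pi(i_{C(\lambda)})$. The formula for $s_\alpha i^\circ_\lambda$ is clear. Let $C=C(\lambda)$. We have $z_C=i_C+v\,i_{C_1}$, where $C_1$ is the reflection of $C$ in the hyperplane $\langle x,\alpha^\vee\rangle=a$. If $r<p$ then $C_1=C(\lambda_1)$, because $s_\alpha$ permutes $R^+\smallsetminus\{\alpha\}$. If $r=p$ we must show that $\pi(i_{C_1})=0$. In this case $C'=C_1+\alpha$ is the reflection of $C$ in a hyperplane through $x_\lambda$, and $z_{C'}=i_{C'}+v\,i_C$. At $v=1$ we have $\pi(z_{C'})=\pi(z_C)$, hence $\pi(i_{C'})=\pi(i_{C_1})$. So the value of $\pi(i_{C_1})$ at $1$ is finitely supported and invariant under a non-zero translation. It is therefore zero, and so is $\pi(i_{C_1})$, whose coefficients are non-negative.
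\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}

\begin{thm}\label{thm:positive}
An admissible grading of $\su$ is positive if and only if Lusztig's formula holds for $\su$.
\end{thm}

\begin{proof}
Let $z$ be the standard family of the grading. Lusztig's formula says that $z$ and $z^\circ$ agree at $v=1$. By Propositions \ref{prop:unique} and \ref{prop:generic}, it holds if and only if $z$ is positive.

A positive grading clearly gives a positive family. For the converse, filter $Q(\lambda)$ by the submodules generated by its weight spaces, taken in decreasing order. This is a graded filtration whose quotients are sums of shifted baby Verma modules. The multiplicity of $Z(\nu)\langle j\rangle$ is $\dim\Hom(Q(\lambda),Z'(\nu)\langle j\rangle)$. Since $[Z'(\nu)]=\overline{z_\nu}$, this gives
\[
[Q(\lambda)]=z_\lambda+\sum_{\nu>\lambda}d_{\nu\lambda}z_\nu.
\]
If $z$ is positive, the radical of each $Q(\lambda)$ is thus in positive degrees. Hence so is $J$.
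\end{proof}

Theorem \ref{thm:main}(i) follows from this theorem and Lemma \ref{lem:quadratic}.

\section{Geometric gradings}\label{sec:geometric}

In this section either $G$ is semi-simple and $p$ is odd and very good, or $G=\GL(n)$ and $p$ is arbitrary. We construct an admissible grading which is Koszul whenever it is positive.

\subsection{Review of \cite{BMR2}}\label{ss:BMR}

Without changing $\su$, we can assume that $\mu+\rho$ is a character of a standard parabolic subgroup $P$, and that its stabilizer in $W$ modulo $p\bbX$ is $W_P$. This is \cite[1.5.2]{BMR2}, and is obvious for $\GL(n)$. Identify $\fg$ with $\fg^*$, and put
\[
\cP=G/P,\qquad Y=(G\times^P\mathfrak p)^{(1)},\qquad \fZ=\Gamma(Y,\cO_Y).
\]
The morphism $Y\to{\rm Spec}(S)$ is projective. It is finite over the regular elements, and the complement of their inverse image has codimension at least $2$. (See \cite[\S1.9]{BR} for the Grothendieck resolution, which surjects onto $Y$ and has the same dimension.)

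The variety $G\times^P\mathfrak p$ is the zero locus in $\fg\times\cP$ of a regular section of the tangent bundle of $\cP$. So $\omega_Y$ is trivial, and $\cO_Y$ has a Koszul resolution with terms $S\otimes\Omega^i_{\cP^{(1)}}$. Now $H^j(\cP,\Omega^i)$ vanishes for $j\neq i$, and for $j=i$ its dimension is the number of Schubert cells of dimension $i$ \cite[II.6.18]{Ja}. Hence $H^{>0}(Y,\cO_Y)=0$, and $\fZ$ is free over $S$, with graded rank the Poincar\'e polynomial of $W/W_P$. For $\GL(n)$ it follows that
\begin{equation}\label{eq:center}
\fZ=S\otimes_{{\rm S}(\ft^{(1)})^W}{\rm S}(\ft^{(1)})^{W_P}.
\end{equation}
Indeed, the natural map from right to left is generically bijective, and both sides are free of the same graded rank.

Let $\wh S$ be the completion of $S$ at $0$; a hat denotes base change to $\wh S$. By Grothendieck's existence theorem, coherent sheaves on $\wh Y$ are the same as on the formal neighborhood of the zero section. Let $U$ be the direct factor of $\cU\fg\otimes_S\wh S$ which lifts $\su$. It is free over $\wh S$, and has finite global dimension.

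\begin{thm}[Bezrukavnikov--Mirkovi\'c--Rumynin]
There is a vector bundle $\wh\cM$ on $\wh Y$ such that $\Ext^{>0}(\wh\cM,\wh\cM)=0$ and $\End(\wh\cM)\cong U$ as $\wh S$-algebras.
\end{thm}

\begin{proof}
This is the splitting bundle of \cite[\S\S1.3--1.5]{BMR2}. We recall the argument for $\GL(n)$, to make clear that it applies to $p=2$.

Let $M$ and $P_{\rm u}$ be the Levi factor and the unipotent radical of $P$. Let $\widetilde\cD$ be the sheaf on $\cP$ of $M$-invariant crystalline differential operators on $G/P_{\rm u}$. It is locally isomorphic to $\cD_\cP\otimes\cU\fm$, and its center contains $\cO_Y$ and $(\cU\fm)^M$. Its associated graded is the structure sheaf of $G\times^P\mathfrak p$. The Capelli elements show that $(\cU\fm)^M={\rm S}(\ft)^{(W_P,\bullet)}$, with associated graded ${\rm S}(\fm)^M$, and similarly for $G$. So the computation of $R\Gamma(\cO_Y)$ above gives
\[
R\Gamma(\widetilde\cD)=\cU\fg\otimes_{{\rm S}(\ft)^{(W,\bullet)}}{\rm S}(\ft)^{(W_P,\bullet)}.
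\]
Let $\cD(\mu)$ be the direct factor of the pull-back of $\widetilde\cD$ to $\wh Y$ defined by the character $\mu$ of $(\cU\fm)^M$. As $\ft^*/W_P\to\ft^*/W$ is \'etale at $\mu$, we have $R\Gamma(\cD(\mu))=U$.

The blocks of $\mu$ and $-\rho$ in $(\cU\fm)_0$ are Steinberg blocks, hence matrix algebras, and $\cD_\cP$ is an Azumaya algebra \cite[\S2.2]{BMR}. So $\cD(\mu)$ and $\cD(-\rho)$ are Azumaya algebras of rank $p^{|R|}$ on $\wh Y$. The line bundle $\cO_\cP(\mu+\rho)$ gives a Morita equivalence between them. Finally, the Steinberg factor of $\cU\fg\otimes_S\wh S$ is a matrix algebra of rank $p^{|R|}$ over $\wh S$. Its pull-back to $\wh Y$ maps to $\cD(-\rho)$, necessarily isomorphically. Hence $\cD(-\rho)$ and $\cD(\mu)$ split.
\end{proof}

Let $\Gm$ act on $Y$ by dilation, so that $\fg^{(1)}\subset S$ has degree $1$ or $2$. By Vologodsky's lemma, each indecomposable summand of $\wh\cM$ has an equivariant structure, and so comes from an equivariant bundle $\cM_i$ on $Y$ (see \cite[\S\S6.3, 9.4]{R1}). Put
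\[
\cM=\bigoplus_iL_i\otimes\cM_i,\qquad A=\End(\cM),
\]
where the $\wh\cM_i$ are pairwise non-isomorphic and the multiplicity spaces $L_i$ are in degree $0$. Let $e_i\in A$ be the projection to $L_i\otimes\cM_i$. The algebra $A$ is graded, and any $\wh S$-algebra isomorphism $\wh A\cong U$ induces a grading of $\su\cong A\otimes_S\bk$. Here $\su/J=\prod\End(L_i)$ is in degree $0$. When $\fg^{(1)}$ has degree $2$, we call such a grading \emph{geometric}. We are free to shift each $\cM_i$, and to compose the isomorphism with an inner automorphism.

\subsection{Admissibility}

\begin{lem}\label{lem:auto}
Let $\phi$ be an automorphism or anti-automorphism of $\wh A$ which preserves $\fg^{(1)}$. After composing with an inner automorphism, $\phi$ preserves $A$, permutes the $e_i$, and raises degrees on $e_iAe_j$ by $n_i-n_j$, for some integers $n_i$.
\end{lem}

\begin{proof}
The ring $\fZ$ is a normal domain, and $Y\to{\rm Spec}(\fZ)$ is an isomorphism outside codimension $2$ on both sides. Hence $V=\Gamma(\cM)$ is a reflexive graded $\fZ$-module, and $A=\End_\fZ(V)$ has center $\fZ$. The same holds after completion.

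For $t\in\bk^\times$, let $\gamma(t)$ be the commutator of $\phi$ and $t$ acting on $\wh\fZ$. It lies in the finite group of $\wh S$-automorphisms of $\wh\fZ$. The divisible group $\bk^\times$ acts trivially on this group. So $\gamma$ is a homomorphism, and is trivial. Thus $\phi$ induces a graded automorphism of $\fZ$.

Let $V'$ be $V$, or its dual if $\phi$ is an anti-automorphism, with the action of $\fZ$ twisted by this automorphism. Then $\phi$ is a $\wh\fZ$-algebra isomorphism $\End(\wh{V'})\to\End(\wh V)$. By the Skolem--Noether theorem in codimension one, it is induced by an isomorphism $(N\otimes\wh{V'})^{**}\cong\wh V$, where $N$ is reflexive of rank one. The class group of $\wh\fZ$ is $\Pic(\wh Y)$, which equals $\Pic(\cP^{(1)})$ because $H^1(Y,\cO_Y)=0$. So $N$ is the completion of a graded module $N_0$.

The graded modules $(N_0\otimes V')^{**}$ and $V$ have isomorphic completions. Hence they have the same indecomposable summands, up to shift \cite{AR}. We obtain an isomorphism between them which matches the isotypic components and is homogeneous on each. It induces a map with the required properties. It differs from the first isomorphism by a unit of $\wh A$.
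\end{proof}

\begin{prop}\label{prop:admissible}
The block $\su$ has an admissible geometric grading.
\end{prop}

\begin{proof}
Start with $\fg^{(1)}$ in degree $1$, and let $c_1$ be the resulting cocharacter of $\Aut(\su)$. Let $D$ be the torus of conjugations by the units $\sum t_ie_i$ ($t_i\in\bk^\times$). Let $H$ be generated by $D$, by $c_1(\Gm)$, and by the conjugations by $1+J$. This group is connected, solvable and trivial on $\su/J$. Inner automorphisms normalize $H$ and act trivially on $H/H_{\rm u}$.

Both $G$ and $\tau$ act on $U$, preserving $\fg^{(1)}$. By Lemma \ref{lem:auto} they normalize $H$, and $\tau(\bar c_1)=\bar c_1\bar\delta$ for a cocharacter $\delta$ of $D$. Put $c=c_1^2\delta$. This is the geometric grading obtained by doubling degrees and shifting the $\cM_i$. Moreover $\bar c=\bar c_1\cdot\tau(\bar c_1)$ is fixed by $\tau$. By Lemma \ref{lem:symmetric}, a conjugate of $c$ under $H$ is symmetric. Since $c_1$ commutes with $c$, the conjugating element can be taken inner, so this conjugate is again geometric.

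For a geometric grading, the algebra $\widetilde\su\cong A\otimes_S\bk[\epsilon]$ of \S\ref{ss:admissible} is graded, with $\epsilon$ in degree $2$. So the classes $\xi_L$ have degree $2$.
\end{proof}

\subsection{A Koszulity criterion}

Fix a geometric grading, and put $X=(T^*\cP)^{(1)}$, with $\Gm$ acting as in \cite[\S1.1]{R2}. The next lemma is contained in \cite[\S10]{R1} under the assumptions of that paper.

\begin{lem}\label{lem:Phi}
There is an equivalence of triangulated categories
\[
\Phi:\cD^b\Mod^{\rm fg,gr}(\su)\xrightarrow{\sim}\cD^b\Coh^{\Gm}(X),\qquad\Phi(V\langle1\rangle)\cong\Phi(V)[-1]\langle1\rangle.
\]
\end{lem}

\begin{proof}
We first check, as in \cite[\S3.5]{BMR}, that $\cM^\vee$ and its shifts generate $\cD^b\Coh^{\Gm}(Y)$. The graded algebra $A$ has finite global dimension. So every equivariant line bundle $\mathcal L$ fits in a triangle $\cF'\to\mathcal L\to\cF''$, with $\cF'$ in the thick subcategory generated by these objects and $R\Hom(\cM^\vee,\cF'')=0$. As $\omega_Y$ is trivial, Grothendieck duality gives $R\Hom(\cF'',\cM^\vee)=0$, and the triangle splits. We have $\cF'\neq0$ because $Y$ is generically finite over $S$. Hence $\cF''=0$, and we conclude since line bundles generate.

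Thus $R\Gamma(\cM\otimes-)$ and $\cM^\vee\otimes_A^L-$ are inverse equivalences between the derived categories of equivariant quasi-coherent sheaves and of graded $A$-modules. They match the objects with bounded coherent cohomology. Now consider the Koszul dg-algebras $\cO_Y\otimes\Lambda(\fg^{(1)})$ and $A\otimes\Lambda(\fg^{(1)})$. The same formulas define adjoint functors between their derived categories of dg-modules. These commute with forgetting the action of $\Lambda(\fg^{(1)})$, so they are equivalences with the same property.

The second dg-algebra is quasi-isomorphic to $\su$, as $A$ is free over $S$. The first is the structure sheaf of the derived intersection of $Y$ with the zero section in $(\fg\times\cP)^{(1)}$. Since $Y$ is the orthogonal of $X$, linear Koszul duality (\cite[Theorem 2.3.10]{R1}, in the form of \cite[\S1.1]{R2}) identifies its equivariant coherent derived category with $\cD^b\Coh^{\Gm}(X)$, with the stated effect on shifts.
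\end{proof}

\begin{prop}\label{prop:criterion}
A positive geometric grading is Koszul. In this case $\cE:=\Phi(\bigoplus_iL_i)$ is a tilting generator on $X$, whose endomorphism ring is $\Ext^\bullet_\su(\bigoplus L_i,\bigoplus L_i)$.
\end{prop}

\begin{proof}
Put $L=\bigoplus L_i$, and let $E=R\Hom_X(\cE,\cE)$, computed without equivariance. By Lemma \ref{lem:Phi},
\[
H^k(E)=\bigoplus_{j\in\bbZ}\Ext^{k+j}(L,L\langle j\rangle).
\]
The grading is positive, so the $i$-th term of a minimal projective resolution of $L$ lives in degrees $\geq i$. Hence $H^k(E)=0$ for $k>0$.

The moment map $X\to{\rm Spec}(S)$ is proper, so $E$ is a bounded complex of $S$-modules with finitely generated cohomology. The complex $R\mathcal Hom(\cE,\cE)$ is self-dual and $\omega_X$ is trivial. Grothendieck duality therefore gives
\[
E\cong R\Hom_S(E,S)[b],\qquad b=\dim\fg-\dim X.
\]
Each $H^k(E)$ has support of codimension at least $b$, so $\Ext^q_S(H^k(E),S)=0$ for $q<b$. This group contributes to the right hand side in degree $q-k-b$. As only $k\leq0$ occurs, $E$ has no cohomology in negative degrees.

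So $E$ is concentrated in degree $0$, which means that $\Ext^i(L,L\langle j\rangle)=0$ for $i\neq j$. Finally, $\cE$ generates because $L$ does.
\end{proof}

\section{Koszulity of blocks in good characteristic}\label{sec:good}

Theorem \ref{thm:positive} and Propositions \ref{prop:admissible}, \ref{prop:criterion} show that, for the groups of section \ref{sec:geometric}, a block satisfying Lusztig's formula has a geometric grading which is Koszul. In this section we pass from $\GL(n)$ to $\SL(n)$, which needs an argument when $p$ divides $n$.

\subsection{The case of $\SL(n)$}

\begin{prop}\label{prop:SL}
For any $p$, a block of $(\cU\mathfrak{sl}_n)_0$ which satisfies Lusztig's formula admits a Koszul grading.
\end{prop}

\begin{proof}
Let $\sigma$ be the automorphism $x\mapsto x+{\rm tr}(x)$ of $\cU\mathfrak{gl}_n$. It has order $p$ and fixes $S$. In $(\cU\mathfrak{gl}_n)_0$ it permutes cyclically the $p$ primitive idempotents of the subalgebra generated by the matrix unit $E_{11}$. Hence its ring of invariants is $(\cU\mathfrak{sl}_n)_0$, and is Morita equivalent to $(\cU\mathfrak{gl}_n)_0\rtimes\langle\sigma\rangle$.

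Lift a weight of the given block to $\GL(n)$. Its block $\su$ satisfies Lusztig's formula, and we fix a Koszul geometric grading on it. If $\sigma(\su)\neq\su$, the given block is isomorphic to $\su$. So assume that $\sigma(\su)=\su$. Koszul gradings pass to direct factors and to Morita equivalent algebras \cite[F.3]{AJS}, so it is enough to find one on $\su\rtimes\langle\sigma\rangle$.

\emph{First step}: we show that
\begin{equation}\label{eq:trace}
\fZ^\sigma=S+\Tr(\fZ),\qquad\text{where }\Tr=1+\sigma+\dots+\sigma^{p-1}.
\end{equation}
The Harish-Chandra center is generated by the coefficients of a monic polynomial, whose roots at $\lambda$ are the coordinates of $\lambda+\rho$. The automorphism $\sigma$ adds $1$ to these roots. So each residue modulo $p$ occurs $n/p$ times in $\mu+\rho$, and in $U$ the polynomial splits into $p$ factors of degree $n/p$, one for each residue. Applying $x\mapsto x^p-x$ to their roots gives monic polynomials $f_j$ ($j\in\mathbb F_p$), which $\sigma$ permutes cyclically. Let $c_{kj}$ be the $k$-th coefficient of $f_j$, and $a_k$ that of $\prod f_j$. Then \eqref{eq:center} reads $\fZ=S\otimes_{\bk[a]}\bk[c]$.

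Traces form an ideal of $\bk[c]^\sigma$. As $\sigma$ permutes the monomials, the quotient is generated by the products $\prod_jc_{kj}$. Such a product is congruent to $a_{pk}$ modulo traces. Thus $\bk[c]^\sigma=\bk[a]+\Tr(\bk[c])$, and \eqref{eq:trace} follows because $S$ is flat over $\bk[a]$.

\emph{Second step}: by Lemma \ref{lem:auto}, there is $t\in\wh A^\times\sigma\subset\wh A\rtimes\langle\sigma\rangle$ such that conjugation by $t$ raises degrees on $e_iAe_j$ by $n_i-n_j$. It preserves $J/J^2$, which is in degree $1$. Since $\su$ is a block, all the $n_i$ are equal. So conjugation by $t$ preserves degrees.

Put $b=t^p\in\wh A^\times$, and let $b_0$ be its component of degree $0$. It is a unit, being congruent to $b$ modulo the radical. Conjugation by $b$ preserves degrees, so it agrees with conjugation by $b_0$. Hence $b=zb_0$, where $z\in\wh\fZ$ has constant term $1$. As $t$ commutes with $b$ and $b_0$, we have $\sigma(z)=z$. Applying \eqref{eq:trace} degree by degree, we can write
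\[
z=s\cdot y\,\sigma(y)\cdots\sigma^{p-1}(y),
\]
with $s\in\wh S$ and $y\in\wh\fZ$ of constant term $1$. Replace $t$ by $y^{-1}t$. Then $t^p=sb_0$, which becomes $b_0$ in $\su$.

We can therefore grade $\su\rtimes\langle\sigma\rangle=\bigoplus_{k<p}\su\,t^k$ by placing $t$ in degree $0$. The part of degree $0$ is isomorphic to $(\su/J)\rtimes\langle\sigma\rangle$. It is semi-simple, because $\sigma$ shifts highest weights by the trace and so permutes the simple modules freely. Inducing a linear projective resolution of $\su/J$ gives a linear projective resolution of it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}\label{ss:proofii}

A block of $\Uz$ is a tensor product of blocks for the quasi-simple factors of $G$. It satisfies Lusztig's formula if and only if they all do, and a tensor product of Koszul algebras is Koszul. So we can assume that $G$ is quasi-simple. Type $\mathbf A$ is Proposition \ref{prop:SL}. In the other types a good prime is odd and very good, so section \ref{sec:geometric} applies. \qed

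Corollary \ref{cor:main} follows from Theorem \ref{thm:main}(i), (ii) and the remarks after Definition \ref{def:LF}.

\section{The Koszul dual rings}\label{sec:dual}

In this section we prove Theorem \ref{thm:dual}, and keep its assumptions.

\subsection{Review of some results of \cite{R1}}

By \cite[\S10.4]{R1}, the closure of the alcove of $\lambda$ contains a weight $\mu$ with stabilizer $W_P$. We use the notation of section \ref{sec:geometric} for this weight. Let $(\cU\fg)^\lambda$ be the quotient of $\cU\fg$ with Harish-Chandra character $\lambda$.

The sheaf $\cD^\lambda_\cP$ is an Azumaya algebra on $X$, with a splitting bundle $\cV$ on $\wh X$ \cite[1.10.3]{BMR2}. For complexes supported on the zero section, put $\Upsilon=R\Gamma(\cV\otimes-)$. We regard its values as complexes of $(\cU\fg)^\lambda$-modules.

We use the following facts from the proof of \cite[Theorem 10.2.4]{R1}. After twisting $\Phi$ by a line bundle, the indecomposable projective $\su$-modules have graded lifts $Q_i$ such that the objects $\cG_i=\Phi(Q_i)$ are supported on the zero section, and:
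\begin{enumerate}
\item[(a)] the $\Upsilon(\cG_i)$ are pairwise non-isomorphic simple $(\cU\fg)^\lambda$-modules;
\item[(b)] the maps $\Ext^k_X(\cG_i,\cG_j)\to\Ext^k_{(\cU\fg)^\lambda}(\Upsilon\cG_i,\Upsilon\cG_j)$ are injective.
\end{enumerate}
Here (a) comes from \cite[(10.2.10)]{R1}. By \cite[(10.2.6), (10.2.9)]{R1}, the map in (b) is the map induced on $\Hom(Q_i\langle k\rangle,Q_j)$ by translation out of the wall, which is a faithful functor.

These facts do not depend on \eqref{eq:hyp}. The three formulas just cited are derived from the regular case, from localization for $\su$, and from linear Koszul duality. The only other ingredient is the comparison of $\Upsilon$ with its analogue on the full flag variety \cite[1.10.7]{BMR2}. This expresses that pull-back of $\cD$-modules along $G/B\to\cP$ preserves $R\Gamma$, and does not need $\Upsilon$ to be an equivalence.

\subsection{Proof of Theorem \ref{thm:dual}}

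Shift the $\cM_i$ so that the head of each $Q_i$ is in degree $0$. We have $\Ext^k_X(\cG_i,\cG_j)=\Hom(Q_i\langle k\rangle,Q_j)$, so the grading is positive by (a) and (b). By Proposition \ref{prop:criterion}, $\cE=\bigoplus\Phi(L_i)$ is a tilting generator. Put $E=\End(\cE)$. Then $R\Hom(\wh\cE,-)$ identifies $\cD^b\Coh(\wh X)$ with the perfect complexes of right $\wh E$-modules.

The complex $R\Hom(\cG_j,\Phi(L_i))$ is $\bk$ if $i=j$, and $0$ otherwise. By Serre duality, the objects $\cG_j[\dim X]$ thus correspond to the simple $\wh E$-modules. By (a), $R\Hom(\cV^\vee,\cG_j)$ is non-zero and concentrated in degree $0$ for all $j$. Considering a minimal projective complex, we see that $\cV^\vee[\dim X]$ corresponds to a projective generator.

It follows that $\Ext^{>0}(\cV,\cV)=0$. In other words, $R^k\Gamma(\cD^\lambda_\cP)\otimes_S\wh S=0$ for $k>0$. It also follows that $R\Gamma(\cV\otimes-)$ is an equivalence with the perfect complexes over
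\[
B:=\End(\cV)=\Gamma(\cD^\lambda_\cP)\otimes_S\wh S,
\]
and that the $\Upsilon(\cG_j)$ are the simple $B$-modules. By (a), $(\cU\fg)^\lambda\otimes_S\wh S$ surjects onto $B/{\rm rad}(B)$. By (b) for $k=1$, it surjects onto $B/{\rm rad}(B)^2$. Both algebras are finite over $\wh S$, so it surjects onto $B$.

We have shown that the finitely generated $S$-modules $R^k\Gamma(\cD^\lambda_\cP)$, $k>0$, and ${\rm Coker}(\cU\fg\to\Gamma(\cD^\lambda_\cP))$ vanish near $0$. Their supports are closed $G$-stable subsets of the nilpotent cone. Every non-empty subset of this kind contains $0$, so these modules are zero. \qed

\section{Bad characteristic}\label{sec:bad}

In this section we test Lusztig's formula with Jantzen's sum formula, and complete the proof of Theorem \ref{thm:main}.

\subsection{Two sum formulas}

Let $\chi$ denote Weyl characters, and $v_p$ the $p$-adic valuation. For a restricted weight $\lambda$ put
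\[
\Sigma(\lambda)=\sum_{\beta>0}\ \sum_{0<mp<\langle\lambda+\rho,\beta^\vee\rangle}v_p(mp)\,\chi(s_\beta\bullet\lambda+mp\beta).
\]
By \cite[II.8.19]{Ja}, this is the sum of the characters of the terms of a decreasing filtration, whose first term is the radical of the Weyl module. So $\Sigma(\lambda)$ and $\chi(\lambda)-\ch L(\lambda)$ involve the same simple $G_1T$-modules.

Let $\Sigma^\circ(\lambda)$ be the same sum with $v_p(mp)$ replaced by $1$. Define formal characters $\ch^\circ(\nu)$, with support bounded above, by the equations
\[
\ch Z(\lambda)=\sum_{\nu\in W_\aff\bullet\lambda}m_{C(\lambda),C(\nu)}\ch^\circ(\nu)\qquad(\lambda\in\bbX).
\]
Lusztig's formula holds for a block if and only if $\ch^\circ(\lambda)=\ch L(\lambda)$ for its restricted weights.

\begin{lem}\label{lem:sum}
For $\lambda$ restricted, we have
\[
\chi(\lambda)-\ch^\circ(\lambda)=\sum a_\nu\ch^\circ(\nu),\qquad\Sigma^\circ(\lambda)=\sum b_\nu\ch^\circ(\nu),
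\]
with integers $0\leq a_\nu\leq b_\nu$ such that $a_\nu=0$ implies $b_\nu=0$. In particular, if Lusztig's formula holds for the block of $\lambda$, then $\Sigma(\lambda)$ and $\Sigma^\circ(\lambda)$ involve the same simple modules.
\end{lem}

\begin{proof}
Take $\mu=\lambda$. Specialize the map $\pi$ of \S\ref{ss:generic} at $v=1$, and compose it with $l_\nu\mapsto\ch^\circ(\nu)$. By Proposition \ref{prop:generic}, this sends $[Z(C)]$ to $\ch Z(\lambda_C)$. The identity
\[
\chi(\nu)\prod_{\beta>0}(1-e^{-p\beta})=\sum_{w\in W}\det(w)\ch Z(w\bullet\nu)
\]
and its analogue for $G'$ show that it sends $\chi(C)$ to $\chi(\lambda_C)$. Now apply this map to the sum formula of $G'$ for $C(\lambda)$. All valuations in that formula equal $1$, since $\ell\gg0$, so its image is $\Sigma^\circ(\lambda)$.
\end{proof}

\begin{lem}\label{lem:levi}
If Lusztig's formula holds for all blocks of $G$, it holds for all blocks of any standard Levi subgroup $M$.
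\end{lem}

\begin{proof}
Let $\lambda,\nu$ be conjugate under the affine Weyl group of $M$. Let $w$ be the element of this group which takes the $M$-alcove of $x_\lambda-\varepsilon\rho$ to that of $x_\nu-\varepsilon\rho$. Then $w\bullet\lambda=\nu$. Also $wC(\lambda)=C(\nu)$, because $W_M$ permutes the positive roots outside $M$. Now baby Verma multiplicities are the same for a group and a Levi subgroup when the weights differ by a sum of roots of the latter. We apply this to $G$ and to $G'$.
\end{proof}

\subsection{Five examples}\label{ss:examples}

We show that Lusztig's formula fails for some block in five cases.

First take $\SL(p+3)$, for any $p$. (To our knowledge, the failure for this group was first noticed by Andersen and Jantzen.) Let
\[
\lambda+\rho=(p^2+p,\ p^2+1,\ p^2-p+1,\ \dots,\ p+1,\ 1,\ 0).
\]
A term of the sum formula which moves one of the $p+1$ middle coordinates creates a repeated coordinate, so it vanishes. The highest root gives non-zero terms $\chi_1,\dots,\chi_p$, except for $m=(p+1)/2$, and $\chi_m=-\chi_{p+1-m}$. Hence $\Sigma^\circ(\lambda)=0$ and $\Sigma(\lambda)=\chi_p\neq0$, and Lemma \ref{lem:sum} applies.

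The other four cases are in the table, with Bourbaki's numbering. It lists all non-zero terms $\chi(s_\beta\bullet\lambda+mp\beta)$, with $mp$ as a subscript.
{\small\[
\begin{array}{c|c|c|l|c}
\text{type}&p&\lambda&\text{non-zero terms}&\nu\\ \hline
\mathbf C_2&2&\omega_2&-\chi(0)_2,\ \chi(0)_4&0\\
\mathbf D_4&2&\omega_2+\omega_3+\omega_4&-\chi(\omega_1)_4,\ \chi(\omega_3+\omega_4)_8&\omega_1\\
\mathbf C_3&3&\omega_1+2\omega_2&\chi(3\omega_1)_3,\ -\chi(3\omega_1)_3,\ -\chi(\omega_3)_3,\ \chi(\omega_1+\omega_2)_9&\omega_3\\
\mathbf G_2&3&\omega_1+\omega_2&\chi(0)_3,\ \chi(\omega_1)_3,\ -\chi(\omega_2)_3,\ \chi(\omega_2)_9&\omega_2
\end{array}
\]}%
In each row $L(\nu)$ has coefficient $0$ in $\Sigma^\circ(\lambda)$ and $1$ in $\Sigma(\lambda)$. For $\mathbf D_4$ we use that $L(\omega_1)$ occurs once in $\chi(\omega_3+\omega_4)$, and for $\mathbf C_3$ that $L(\omega_3)$ occurs once in $\chi(\omega_1+\omega_2)$. On restricting to a Levi subgroup, these are the multiplicities of the trivial module in $\mathfrak{sl}_4$ for $p=2$ and in $\mathfrak{sl}_3$ for $p=3$.

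\subsection{End of the proof of Theorem \ref{thm:main}}

\begin{prop}\label{prop:bad}
Let $G$ be quasi-simple and $p$ bad. If $G$ is of type $\mathbf G_2$ and $p=2$, then $\Uz$ is Koszul and Lusztig's formula holds for all blocks. In every other case, both statements are false.
\end{prop}

\begin{proof}
For $p=2$, the types $\mathbf B_n$, $\mathbf C_n$, $\mathbf F_4$ have a Levi subgroup of type $\mathbf C_2$, and the types $\mathbf D_n$, $\mathbf E_n$ have one of type $\mathbf D_4$. For $p=3$, the type $\mathbf F_4$ has one of type $\mathbf C_3$, the types $\mathbf E_n$ have one of type $\mathbf A_5$, and $\mathbf G_2$ is in the table. For $p=5$, the type $\mathbf E_8$ has one of type $\mathbf A_7$. In all these cases Lusztig's formula fails for some block, by \S\ref{ss:examples} and Lemma \ref{lem:levi}. By Theorem \ref{thm:main}(i), $\Uz$ is not Koszul.

For $\mathbf G_2$ and $p=2$, we have $\fg\cong\mathfrak{sl}_4/\bk\,{\rm Id}$ (see \cite{CE}). The isomorphism respects the $p$-maps, as the center is trivial. Since ${\rm Id}^{[2]}={\rm Id}$, the algebra $\Uz$ is a direct factor of $(\cU\mathfrak{sl}_4)_0$. It is the product of the Steinberg block, which is semi-simple, and of the principal block, whose restricted weights are $0$, $\omega_2$ and $\omega_1+\omega_3$.

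For $\SL(4)$ and $p=2$ one finds $\Sigma^\circ(0)=\Sigma^\circ(\omega_2)=0$ and $\Sigma^\circ(\omega_1+\omega_3)=\chi(0)$. By Lemma \ref{lem:sum}, the three characters $\ch^\circ$ are $\chi(0)$, $\chi(\omega_2)$ and $\chi(\omega_1+\omega_3)-\chi(0)$. These are the characters of the simple modules, of dimensions $1$, $6$ and $14$. So this block is Koszul by Proposition \ref{prop:SL}. Hence $\Uz$ is Koszul, and Lusztig's formula for $G$ follows from Theorem \ref{thm:main}(i).
\end{proof}

We can now prove Theorem \ref{thm:main}(iii). The algebra $\Uz$ is Koszul if and only if all its blocks are, so the condition is necessary by (i). For sufficiency we may assume that $G$ is quasi-simple, as in \S\ref{ss:proofii}. We then apply (ii) if $p$ is good, and Proposition \ref{prop:bad} if $p$ is bad. \qed

\end{document}
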